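\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathsf D}
\newcommand{\Yu}{\mathsf C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\II}{\mathbf I}
\newcommand{\bt}{\mathbf t}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\lann}{\langle\!\langle}
\newcommand{\rann}{\rangle\!\rangle}

\begin{document}
\title[The noncommutative double octic]
{Mirror symmetry in all genera for the noncommutative double octic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The intersection of four quadrics in $\PP^7$ is derived equivalent to a
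noncommutative resolution of a double octic with 84 nodes. We prove that the
two Gromov-Witten theories are related by analytic continuation in every
genus, as predicted by Katz, Klemm, Schimannek, and Sharpe. A single
polynomial, evaluated at the two maximally unipotent points of the
Picard-Fuchs equation, yields both genus $g$ potentials. Both theories satisfy
the holomorphic anomaly equation, and the expansion at the second point has an
integral Gopakumar-Vafa form refined by 2-torsion.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Two large volume limits}
Let $\mathsf Q(p)$, $p\in\PP^3$, be a general web of quadratic forms on
$\CC^8$. Two Calabi-Yau 3-folds are attached to the web: the base locus
$X\subset\PP^7$ and the double octic
$$Y=\{\eta^2=\det\mathsf Q(p)\}\subset\PP(1,1,1,1,4)\,.$$
The first is nonsingular. The second has 84 nodes, over the forms of corank 2,
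and no projective small resolution. By Kuznetsov \cite{Ku} and Addington
\cite{Ad}, $D^b(X)$ is the derived category of an analytic small resolution of
$Y$, twisted by a Brauer class of order 2.

In physics, $X$ and the twisted $Y$ are two phases of one theory \cite{CDHPS}.
The Picard-Fuchs operator of $X$,
\begin{equation}\label{PF}
\DD^4-256q\left(\DD+\tfrac12\right)^4,\qquad \DD=q\frac d{dq}\,,
\end{equation}
has a second point of maximally unipotent monodromy (up to sign) at
$q=\infty$. Katz, Klemm, Schimannek, and Sharpe \cite{KKSS}, following
\cite{Sch}, proposed that the higher genus potentials of $X$, continued to that
point, count curves on $Y$ with signs given by a torsion $B$-field. They
carried out the resulting B-model calculation to genus 32. We prove the
correspondence for all genera.

\subsection{Invariants of the nodal octic}\label{inv}
Let $Z$ be a polarized 3-fold with trivial canonical bundle and only nodes. Let
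$Z^\circ$ be the nonsingular locus, and let $\widetilde Z$ be the blow-up of the
nodes, with exceptional divisor $E=\sqcup E_i$. Since $H_1(E)=0$,
$$H_2(Z^\circ,\ZZ)=\{\gamma\in H_2(\widetilde Z,\ZZ)\ |\ \gamma\cdot E_i=0
\text{ for all } i\}\,.$$
For such $\gamma$ of positive degree, let $N^Z_{g,\gamma}$ be the genus $g$
relative Gromov-Witten invariant of $(\widetilde Z,E)$ without markings. Each
degree contains finitely many effective classes. When $Z$ has a projective small
resolution, these numbers compute its Gromov-Witten invariants (Lemma \ref{LR}).

For $Y$, the sign comes from isotropic subspaces. An isotropic 4-plane $\Xi$ of
$\mathsf Q(p)$ determines a square root
$$\eta=\det\big(\Xi\to(\CC^8/\Xi)^*\big)$$
of $\det\mathsf Q(p)$, hence a point of $Y$. Where the corank is at most 1, the
isotropic 4-planes form a fiber bundle with fiber $OG(3,7)$. A local
trivialization is given by intersecting $\Xi$ with a nondegenerate hyperplane.
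The fiber is simply connected, and $c_1(\Xi)$ is even on it. Therefore
$c_1(\Xi)$ mod 2 is pulled back from a unique class
$$\mathsf b\in H^2(Y^\circ,\ZZ/2)\,.$$
We define the {\em twisted invariants} of $Y$ by
$$N^Y_{g,d}=\sum_{\deg\gamma=d}(-1)^{\mathsf b\cdot\gamma}N^Y_{g,\gamma}\,,
\qquad d>0\,.$$
Let $N^X_{g,d}$ be the Gromov-Witten invariants of $X$. For $Z=X,Y$, let
$$F^Z_g(t)=F^Z_{g,\mathrm{cl}}(t)+\sum_{d>0}N^Z_{g,d}\,e^{dt}\,.$$
With $c_g=\frac{|B_{2g}|}{2g(2g-2)!}$, the degree 0 terms are
$$
\begin{array}{c|ccc}
&g=0&g=1&g\geq2\\ \hline
X&16t^3/6&-64t/24&64c_g\zeta(3-2g)\\
Y&2t^3/6&-44t/24&64c_g\zeta(3-2g)+84c_g\mathrm{Li}_{3-2g}(-1)\,.
\end{array}
$$
The last term accounts for the multiple covers of the 84 torsion curves.

\subsection{The correspondence and the holomorphic anomaly}
Let $h_d=\sum_{r=1}^d\frac1r$, and let
$$I_0(q)=\sum_{d\geq0}\binom{2d}d^4q^d,\qquad
I_1(q)=I_0(q)\log q+8\sum_{d>0}\binom{2d}d^4(h_{2d}-h_d)q^d\,.$$
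With $\check q=2^{-16}q^{-1}$, we define
$$\varpi_X=I_0(q),\quad t_X=\frac{I_1(q)}{I_0(q)},\qquad
\varpi_Y=\frac{I_0(\check q)}{2\sqrt q},\quad
t_Y=\frac{I_1(\check q)}{2I_0(\check q)}\,.$$
For both pairs $(\varpi,t)$, the functions $\varpi$ and $\varpi t$ are solutions
of \eqref{PF}. Let
$$\kappa=\frac{256q}{1-256q}\,,\qquad \Yu=\frac{16}{1-256q}\,,\qquad
B=\frac{\DD\varpi}\varpi\,.$$
To each pair, we attach three generators,
\begin{align*}
A_1&=-\frac{\DD^2t}{\DD t}-2B\,,\qquad A_2=-\frac{\DD^2\varpi}\varpi-A_1B\,,\\
A_3&=\frac{\DD^3\varpi-\kappa\,\DD^2\varpi}\varpi
-\left(\frac\kappa2+A_2\right)B\,.
\end{align*}
They are power series in $q$ for $X$ and in $q^{-1}$ for $Y$.

\begin{Thm}\label{main}
There are polynomials $\mathsf P_g\in\CC[\kappa,A_1,A_2,A_3]$, $g\geq1$, for
which the following hold both for $Z=X$ and for $Z=Y$, with
$(\varpi,t)=(\varpi_Z,t_Z)$:
\begin{enumerate}
\item[(i)] $\varpi^2(\DD t)^3\,\partial_t^3F_0^Z=\Yu$,
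\item[(ii)] $\DD F_1^Z+\frac{19}3B=\mathsf P_1$,
\item[(iii)] $(\Yu/\varpi^2)^{g-1}F^Z_g=\mathsf P_g$ for $g\geq2$.
\end{enumerate}
The polynomials are uniquely determined by either choice of $Z$.
\end{Thm}

In particular, the Gromov-Witten invariants of $X$ and the twisted invariants of
$Y$ determine each other genus by genus.

\begin{Thm}\label{HAE}
For $g\geq2$, both theories satisfy the holomorphic anomaly equation
\begin{multline*}
\frac{\partial\mathsf P_g}{\partial A_1}-B\frac{\partial\mathsf P_g}{\partial A_2}
+B^2\frac{\partial\mathsf P_g}{\partial A_3}=\\
\frac{(\DD t)^2}2\left(\frac{\Yu}{\varpi^2}\right)^{g-2}
\left(\partial_t^2F^Z_{g-1}+\sum_{i=1}^{g-1}\partial_tF^Z_i\,
\partial_tF^Z_{g-i}\right).
\end{multline*}
\end{Thm}

\subsection{Integrality and constants}
By Theorem \ref{main}, the numbers $N^Y_{g,d}$ are the coefficients of the
potentials of $X$ at $q=\infty$. They have the torsion refined Gopakumar-Vafa
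form proposed in \cite{KKSS}.

\begin{Cor}\label{GV}
There are integers $n^\pm_{g,d}$, which vanish for fixed $d$ and large $g$, such
that
$$\sum_{g\geq0,\,d>0}N^Y_{g,d}\lambda^{2g-2}Q^d=
\sum_{g\geq0}\,\sum_{d,k>0}\frac{n^+_{g,d}+(-1)^kn^-_{g,d}}k
\left(2\sin\frac{k\lambda}2\right)^{2g-2}Q^{kd}\,.$$
The sums $n^+_{g,d}+n^-_{g,d}$ are the Gopakumar-Vafa invariants of the
nonsingular double octic.
\end{Cor}

The graph sum of Section \ref{pf1} determines $\mathsf P_g$ from lower genus up
to the constants of integration $\mathsf P_g(\kappa,0,0,0)$. Theorem \ref{main}
justifies the use of curves on $Y$ as boundary conditions for these constants.
The calculation of \cite{KKSS} also uses the conifold gap and explicit
Castelnuovo bounds, which we do not prove. Nor do we compare $n^\pm_{g,d}$ with
the sheaf theoretic definition conjectured there.

\subsection{Earlier work and method}
The polynomial structure and the anomaly equation originate in \cite{BCOV,YY}.
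Theorem \ref{HAE} has the form proven by Lho and Pandharipande \cite{LP} for the
formal quintic. The true quintic was treated in \cite{CGL1,CGL2,GJR}, and
further hypersurfaces and the gap in \cite{CGYZ}. For Fermat hypersurfaces, the
continuation to the Landau-Ginzburg point in all genera is the subject of
\cite{LG1,LG2}. For $X$, Clader \cite{Cl} proved a genus 0 correspondence with a
hybrid model.

We first degenerate the web until $X$ contains a plane. Then $X$ and $Y$ both
acquire 10 further nodes and become birational to a complete intersection
$V\subset\PP^4\times\PP^3$. The geometry is due to Micha{\l}ek \cite{Mi} and
Cynk-Rams \cite{CR}. Katz and Schimannek \cite{KS} use such transitions to
describe the $B$-field. We show that $X$ and $Y$ lie at the two ends of {\em one}
boundary curve of the two parameter mirror moduli space of $V$, and we restrict
the higher genus theory of $V$ to that curve.

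The restriction requires the theory of $V$ to be single valued on the moduli
space, which is proven in Sections \ref{sums}--\ref{rat}. The idea of obtaining
such a result from a master space with polynomial invariants is due to Chang,
Guo, and Li \cite{CGL1}. Our master space is a deformation to the normal cone, in
the spirit of Fan and Lee \cite{FL}.

\section{Graph sums}\label{sums}

\subsection{Amplitudes}
We use the formalism of \cite{Wi,ABK,CI} in a pointwise form. A {\em system} on a
vector space $T$ is a collection $\cC$ of symmetric $n$-linear forms
$\cC_{g,n}$, for $2g-2+n>0$. For $\Delta\in\mathrm{Sym}^2T$, let
$$(\Delta*\cC)_{g,n}=\sum_\Gamma\frac1{|\mathrm{Aut}(\Gamma)|}
\mathrm{Cont}_\Gamma\,.$$
The sum is over stable graphs of genus $g$ with $n$ legs, with $\cC$ at the
vertices and $\Delta$ on the edges. By Wick's formula, $\Delta*$ acts by
$\exp(\frac\hbar2\partial_\Delta)$ on the partition function
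$$\exp\Big(\sum\frac{\hbar^{g-1}}{n!}\cC_{g,n}(\mathbf u,\dots,\mathbf u)\Big)\,.$$
Hence $\Delta'*(\Delta*\cC)=(\Delta+\Delta')*\cC$.

Now let $T$ be a Lagrangian subspace of a symplectic space $(\HH,\Omega)$. A
{\em polarization} is a Lagrangian complement of $T$. Two polarizations determine
a {\em propagator} $\Delta_{P,P'}=\sum a_i\otimes b_i\in\mathrm{Sym}^2T$ by
\begin{equation}\label{prop}
P'=\Big\{v+\sum\Omega(v,a_i)b_i\ \Big|\ v\in P\Big\}\,.
\end{equation}
We have $\Delta_{P,P''}=\Delta_{P,P'}+\Delta_{P',P''}$. An {\em amplitude}
assigns a system $\cC^P$ on $T$ to every polarization, subject to
$$\cC^{P'}=\Delta_{P,P'}*\cC^P\,.$$
A system for one polarization extends uniquely to an amplitude.

\subsection{Calabi-Yau 3-folds}\label{cy}
Let $V$ be a nonsingular projective Calabi-Yau 3-fold with $H^1(V)=0$. Let
$H_1,\dots,H_h$ be a basis of $H^2(V)$, with dual basis $H_i^\vee$ of $H^4(V)$.
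On $\HH=H^\ev(V)$, define coordinates and a symplectic form by
$$x^0+\sum x^iH_i+\sum p_iH_i^\vee-p_0[\mathrm{pt}]\,,\qquad
\Omega=\sum_{I=0}^hdp_I\wedge dx^I\,.$$
Let $F_g(t)$ be the Gromov-Witten potentials, including degree 0, and let
\begin{equation}\label{hom}
\cF_g=(x^0)^{2-2g}F_g\Big(\frac{x^1}{x^0},\dots,\frac{x^h}{x^0}\Big)
+\delta_{g1}\Big(1-\frac{\chi(V)}{24}\Big)\log x^0\,.
\end{equation}
The graph $p=d\cF_0$ is a Lagrangian cone. Its tangent space $T$ at any point has
the coordinates $x$ and the polarization $P_V=\{x=0\}$. The {\em amplitude of
$V$} at the point is defined by
$$\cC^{P_V}_{g,n}=d^n\cF_g\,.$$
Let $e_0\in T$ be the position vector of the point. We have
\begin{equation}\label{dil}
\cC^P_{g,n+1}(e_0,\dots)=(2-2g-n)\,\cC^P_{g,n}(\dots)\,,\qquad
\cC^P_{0,3}(e_0,\cdot,\cdot)=0
\end{equation}
for $P=P_V$, and then, by the graph sum, for all $P$. Rescaling the point by $c$
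multiplies $\cC^P_{g,n}$ by $c^{2-2g-n}$.

\subsection{Ancestors}
For a Gromov-Witten theory with state space $H$, double brackets denote the sum
over all curve classes and all additional insertions of a fixed background. Let
$\omega$ be the system on $H[[z]]$ of ancestor correlators: $z$ stands for the
cotangent class $\bar\psi$ pulled back from $\overline M_{g,n}$. Define $S$ by
$$(Sa,b)=(a,b)+\lann\tfrac a{z-\psi},b\rann_{0,2}\,.$$
We write $M^\dagger(z)=M(-z)^*$, so $S^\dagger=S^{-1}$. Let
$\Upsilon=\sum\phi_i\otimes\phi^i$ be the bivector dual to the pairing.

An {\em $R$-matrix} is a power series $R(z)$ of maps between two spaces with
pairings such that $R^\dagger=R^{-1}$. It acts by
$$R\omega=(\mathsf E_R*\omega)\circ R^{-1}\,,\qquad
\mathsf E_R=\frac{\Upsilon-(R^{-1}(z)\otimes R^{-1}(w))\Upsilon}{z+w}\,.$$
The sums are finite, and the action respects composition \cite{G2,PPZ}.

For $V$ as in Section \ref{cy}, give $H^k(V)z^j$ the {\em degree} $\frac k2+j$.
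Setting $z=-1$ identifies the degree 1 part of $H^\ev(V)((z))$ with $\HH$, and
the form $\mathrm{Res}\,(f(-z),g(z))\,dz$ with $\Omega$. The negative powers of
$z$ correspond to $P_V$. Operators which are homogeneous of degree 0 correspond
to linear maps of $\HH$.

Let $\omega^t$ and $S_t$ refer to the background $t\in H^2(V)$. The form
$\omega^t_{g,n}$ vanishes unless the degrees of the inputs sum to $n$. At the
point of the cone with $x=(x^0,x^0t)$, let
$$\omega^x_{g,n}=(x^0)^{2-2g-n}\omega^t_{g,n}\,.$$
The following result compares the two kinds of graph sum. For the quintic, such a
comparison appears in \cite{CGL2}.

\begin{Lemma}\label{AB}
Let $R$ be an $R$-matrix on $H^*(V)$ which is homogeneous of degree $0$ and is the
identity on $H^3(V)$. Let $\Phi=S_t^{-1}R^{-1}$ and $P=\Phi(P_V)$. Then $\Phi$
maps the degree $1$ part of $H^*(V)[[z]]$ onto $T$, and on that part
$$\Phi^*\cC^P_{g,n}=(R\omega^x)_{g,n}
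+\delta_{g1}\,d^n\log x^0\big|_{\Phi^{-1}(e_0)}\,.$$
\end{Lemma}

\begin{proof}
By a linear change of coordinates and rescaling, we may assume $R(0)=1$ and
$x^0=1$. An input of degree 1 is $\mathbf u=(1-\xi)z+u$ with $u\in H^2(V)$. The
vector $e_0+S_t^{-1}\mathbf u$ has coordinates $x=(\xi,\xi t+u)$. By the dilaton
and divisor equations, the genus $g$ potential of $\omega^t$ at $\mathbf u$ is
$$\xi^{2-2g}F_g(t+u/\xi)-\delta_{g1}\tfrac{\chi(V)}{24}\log\xi\,,$$
up to unstable terms. The case $R=1$ follows.

Write $\mathsf E_R=\sum a_i\otimes b_i$. For $v\in z^{-1}H[z^{-1}]$, taking the
residue gives
$$v+\sum\Omega(v,a_i)b_i=R^{-1}[Rv]_-\,.$$
Hence $S_t^{-1}$ carries the part $\mathsf E^0_R$ of bidegree $(1,1)$ to
$\Delta_{P_V,P}$. Let $\mathcal A$ be the partition function of $R\omega^t$. We
must show that $\xi\mathcal A$, restricted to degree 1, is obtained from its
value at $R=1$ by $\exp(\frac\hbar2\partial_{\mathsf E^0_R})$ and the
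substitution $R^{-1}$. These operations form a group action, so we may
differentiate along $R=e^{\epsilon r}$.

Let $r(z)[\mathrm{pt}]=z\nu$ with $\nu=\nu_0+\nu_1z+\nu_2z^2$. Since
$r^\dagger=-r$, we have $r\mathbf u=(\nu_0,u)z$. Pairing the second factor of the
infinitesimal edge $\mathsf E$ with $[\mathrm{pt}]$ yields
$$\frac{r(z)-r(-w)}{z+w}[\mathrm{pt}]=\nu_0+\nu_1(z-w)+\nu_2(z^2-zw+w^2)\,.$$
So $\mathsf E=\mathsf E^0+\nu\otimes1+1\otimes\nu$, and the contraction of
$\mathsf E^0$ with $d\xi$ is $\nu_1+\nu_2z$.

Since $R1=1$, the system $R\omega^t$ comes from a CohFT with unit
\cite[Proposition 2.12]{PPZ}. It therefore satisfies the string equation
$$\partial_1\mathcal A=\Big(\tfrac1{2\hbar}(\mathbf u(0),\mathbf u(0))
+\partial_{[\mathbf u/z]_+}\Big)\mathcal A$$
for arbitrary inputs. Applying $\partial_\nu$ and restricting to degree 1, we find
$$\hbar\,\xi\,\partial_\nu\partial_1\mathcal A=(\nu_0,u)\mathcal A
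+\hbar\,\partial_{\nu_1+\nu_2z}\mathcal A\,.$$
The right side is the commutator of
$-\partial_{r\mathbf u}+\frac\hbar2\partial_{\mathsf E^0}$ with $\xi$, applied to
$\mathcal A$. Therefore
$$\frac d{d\epsilon}(\xi\mathcal A)
=\xi\big(-\partial_{r\mathbf u}+\tfrac\hbar2\partial_{\mathsf E}\big)\mathcal A
=\big(-\partial_{r\mathbf u}+\tfrac\hbar2\partial_{\mathsf E^0}\big)
(\xi\mathcal A)\,,$$
as required.
\end{proof}

\section{Localization graphs}\label{loc}

\subsection{Torus action}
Let $\PP=\prod_{i=1}^h\PP^{n_i}$, with hyperplane classes $H_i$. We call a
Calabi-Yau 3-fold $V\subset\PP$ {\em admissible} if it is a general complete
intersection of ample divisors, two of which have the same class
$L=\sum l_iH_i$. Let $f_1,f_2$ be these two equations. The others define a
nonsingular 5-fold $U$ with $-K_U=2L$. By the Lefschetz theorems, the $H_i$
generate the even cohomology of $U$ and $V$, and odd classes occur only in the
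middle degrees.

Let $s_0,s_1$ be the homogeneous coordinates of $\PP_U(\mathcal O\oplus L)$, with
divisor classes $D$ and $D+L$. Define
$$W=\{s_0f_1=s_1u_1,\ s_0f_2=s_1u_2\}\subset
\PP_U(\mathcal O\oplus L)\times\CC^2\,.$$
The 6-fold $W$ is nonsingular, is projective over $\CC^2$, and has $c_1(W)=L$. The
divisor $s_1=0$ is $V\times\CC^2$, and its complement is a line bundle over $U$.
By the Gysin sequence, $D$ and the $H_i$ generate $H^\ev(W)$.

Let $\CC^*$ scale $s_0,u_1,u_2$ simultaneously. The fixed locus is
$$\{s_1=u_1=u_2=0\}\sqcup\{s_0=0\}=V\sqcup U\,.$$
We specialize the equivariant parameter so that the normal bundle
$L\oplus\mathcal O\oplus\mathcal O$ of $V$ has weights $1,-1,-1$. The state space
of $W$ is then $H^*(V)\oplus H^*(U)$. We lift $D$ to the equivariant class of
$\{s_0=0\}$, so $D|_V=0$.

A curve with class $\beta$ in $\PP$ and $D$-degree $k$ is weighted by $q^\beta y^k$.
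Let $\ell=L\cdot\beta$. Since $k\geq-\ell$, the Novikov ring is
$$\Lambda=\CC[[q_1y^{-l_1},\dots,q_hy^{-l_h},y]]\subset\CC((y))[[q]]\,.$$

\subsection{The $I$-function}
Let $[a]_m=\prod_{j\leq m}(a+jz)/\prod_{j\leq0}(a+jz)$. For a complete intersection
$Z\subset\PP$ of divisors $L_j$, let
$$I_{Z,\beta}(z)=\frac{\prod_j[L_j]_{L_j\cdot\beta}}
{\prod_i[H_i]_{\beta_i}^{n_i+1}}\,,\qquad I_Z=\sum_\beta q^\beta I_{Z,\beta}\,.$$
The variety $W$ is cut out by nef line bundles in the product of $\CC^2$ with a
projective toric manifold, and $c_1(W)$ is nef. Let
$$I_W=\sum_{\beta,k}q^\beta y^k\,I_{U,\beta}\,
\frac{[D+L]_{\ell+k}^2}{[D+L+1]_{\ell+k}\,[D]_k}\,.$$
Only the terms with $\ell\leq1$ contribute to the expansion
$$(1-y)I_W=1+\sigma/z+O(z^{-2})\,,\qquad\sigma=\sigma_1(y)L+\sigma_0\cdot1\,.$$
Here $\sigma_1\in y\CC[[y]]$, and $\sigma_0$ is polynomial in $q$ and lies in the
maximal ideal of $\Lambda$. The equivariant mirror theorem \cite{G1,Co} states
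\begin{equation}\label{mirW}
S_W^{-1}1=(1-y)\,I_W(-z)\,,
\end{equation}
where $S_W$ is taken at the background $\sigma$. Let $\omega^W$ be the ancestor
system at the same background.

\begin{Lemma}\label{poly}
On monomial inputs $az^j$, the system $\omega^W$ takes values in $\CC((y))[q]$.
\end{Lemma}

\begin{proof}
The background multiplies the contribution of $(\beta,k)$ by $e^{\sigma_1\ell}$. The
moduli space of stable maps is proper over $\CC^2$ and has virtual dimension
$3-3g+n+\ell$. Fix homogeneous equivariant insertions. For large $\ell$, the
capped virtual class pushes forward to an equivariant cycle class of dimension
greater than 2 on $\CC^2$, which is zero. Since $L$ is ample, only finitely many
$\beta$ remain.
\end{proof}

\subsection{Vertices, edges, and legs}
We expand the coefficient of every Novikov monomial as a Laurent series at $z=0$.
Let
$$\bt(z)=z+[-zS_W^{-1}1]_+\,.$$
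Consider the Gromov-Witten theory of $V\sqcup U$ twisted by the inverse
equivariant Euler class of the normal bundle. Let $\omega^\bt$ and $S_\bt$ refer to
this theory at the descendent background $\bt(\psi)$. Both are direct sums over $V$
and $U$.

\begin{Prop}\label{Rloc}
The operator $R=S_WS_\bt^{-1}$ is an $R$-matrix over $\Lambda$, equal to $1$ modulo
the maximal ideal, and $\omega^W=R\omega^\bt$. Moreover, $R$ preserves $H^3(V)$ and
$H^5(U)$.
\end{Prop}

\begin{proof}
The argument is Givental's, see \cite{G2,CGT,LP}. Let
\begin{align*}
\mathsf G(u)&=u(z)+\sum\lann u(\psi),\tfrac{\phi_i}{-z-\psi}\rann_{0,2}\,\phi^i\,,\\
\mathsf V&=\sum\lann\tfrac{\phi_i}{-z-\psi},\tfrac{\phi_j}{-w-\psi}\rann_{0,2}\,
\phi^i\otimes\phi^j\,.
\end{align*}
We use three standard facts, valid at any background \cite{KM,G2,CG}. In a stable
correlator, a descendent insertion $u(\psi)$ may be replaced by
$[Su]_+(\bar\psi)$. The other two are
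\begin{equation}\label{std}
\mathsf G(u)=S^{-1}[Su]_+\,,\qquad
\mathsf V=\frac{\Upsilon-(S^{-1}(z)\otimes S^{-1}(w))\Upsilon}{z+w}\,.
\end{equation}

A component of a fixed stable map is {\em moving} if it does not map to the fixed
locus. It is then rational with at most two special points. A {\em cluster} is a
connected component of the union of the other components. At a node between a
cluster and a moving component, the smoothing direction has nonzero weight. The
localization contribution \cite{GP} therefore splits there, with the factor
$\Upsilon/(-\psi-\psi')$. Clusters contribute twisted invariants.

Consider the genus 0 series $z-zS_W^{-1}1$, $S_W^{-1}a$, and $\mathsf V_W$. By the
string equation, the first is $\sigma$ plus a sum of 1-point correlators. Keep the
leading terms $\sigma$ and $a$, and those fixed loci on which all the markings
carrying $z$ or $w$ lie on moving components. We obtain power series
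$$\bt(z)\,,\qquad\mathsf L(z)a\,,\qquad\mathsf E(z,w)\,.$$
The first is indeed $\bt$, since a marking on a cluster contributes only negative
powers of $z$. Cutting along the clusters which contain these markings gives
$$S_W^{-1}a=\mathsf G_\bt(\mathsf La)\,,\qquad
\mathsf V_W=\mathsf V_\bt+(\mathsf G_\bt\otimes\mathsf G_\bt)\mathsf E\,.$$
By \eqref{std}, these identities become
\begin{equation}\label{legedge}
R^{-1}a=[S_\bt\mathsf La]_+\,,\qquad
\mathsf E_R=[(S_\bt\otimes S_\bt)\mathsf E]_{++}\,.
\end{equation}
In particular, $R$ is a power series.

For $\omega^W_{g,n}$, take as vertices the clusters which survive stabilization to
$\overline M_{g,n}$. The rest of the curve consists of genus 0 trees attached to the
vertices along moving components. A tree is a tail, carries one of the $n$
markings, or joins two vertices (possibly equal). We obtain a sum over stable
graphs with background $\bt$, legs $\mathsf L$, and edges $\mathsf E$. After
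conversion to ancestors, \eqref{legedge} identifies the sum with $R\omega^\bt$.

Finally, vary $f_1,f_2$ with $U$ fixed. The monodromy is trivial on $H^*(U)$ and has
no invariants in $H^3(V)$. So the 2-point correlators between $H^3(V)$ and $H^5(U)$
vanish.
\end{proof}

\section{Higher genus series on complete intersections}\label{rat}

\subsection{The Picard-Fuchs module}
Let $V$ be admissible, and let $\theta_i=q_i\partial/\partial q_i$. Let
$$\II(z)=\prod_iq_i^{-H_i/z}\cdot I_V(-z)\,,\qquad\II=\II(-1)=\varpi\,(1+t+\dots)\,.$$
The series $\II(z)$ is homogeneous of degree 0. By the mirror theorem \cite{G1},
$\II$ is the point of the cone of $V$ with $x=(\varpi,\varpi t)$. The tangent space
$T$ there has the basis
$$e_0=\II\,,\qquad e_i=\theta_i\II\,.$$
Fix a basis of monomials $H^\alpha$ of $H^\ev(V)$.

\begin{Lemma}\label{module}
There is a ring $\cR=\CC[q][1/\delta]$, with $\delta(0)\neq0$, for which the free
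module $\cM=\bigoplus_\alpha\cR\,\theta^\alpha\II$ is preserved by all $\theta_i$.
\end{Lemma}

\begin{proof}
Let $e(H)$ be the product of the classes of the equations of $V$. Since they are
ample, the hypergeometric operators which annihilate $\II$ have the form
$$\theta_i^{n_i+1}-e(\theta)\,b_i(\theta)\,q_i$$
and have order $n_i+1$. Let $r(H)$ be a homogeneous relation in $H^\ev(V)$. Then
$er=\sum a_iH_i^{n_i+1}$ as polynomials, so $e(\theta)$ annihilates
$$\Big(r(\theta)-\sum a_i(\theta)b_i(\theta)q_i\Big)\II\,.$$
This series vanishes: its $\beta=0$ term is zero, and $e(H+\beta)$ is invertible for
$\beta\neq0$. Every relation thus lifts to a differential equation of the same order
which reduces to $r(\theta)$ at $q=0$. After inverting a determinant, we can solve
for all derivatives of $\II$ of order at most 4 in terms of the $\theta^\alpha\II$.
\end{proof}

\begin{Prop}\label{rational}
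After $\delta$ is enlarged, still with $\delta(0)\neq0$, the form $\Omega$ is a perfect
$\cR$-valued pairing on $\cM$. Whenever this holds, and $P\subset\cM$ is a
polarization defined over $\cR$, the amplitude of $V$ at $\II$ satisfies
$$\cC^P_{g,n}(e_{I_1},\dots,e_{I_n})\in\cR\,.$$
\end{Prop}

The proof occupies the rest of the section. Let $\cR_y=\CC((y))[q][1/\delta]$. Clearing
denominators shows
\begin{equation}\label{cap}
\cR_y\cap\CC[[q]]=\cR\,.
\end{equation}
Below, dots denote terms of higher degree.

\subsection{Terms of lowest degree}\label{low}
Let $\vartheta=\sum l_i\theta_i$. Define $G(\vartheta,z)\in1+z\QQ[\vartheta][[z]]$ by
$$G(\vartheta-1,z)=(1+z\vartheta)\,G(\vartheta,z)\,,\qquad G(0,z)=1\,.$$
Only $k\geq0$ contributes to $I_W|_V$, and $\vartheta$ acts on $q^{\beta+H/z}$ by
$\ell+L/z$. We find
$$G(L/z,z)\,q^{H/z}I_W|_V=G(\vartheta,z)\sum_{k\geq0}\frac{(yz)^k}{k!}
\prod_{j=1}^k\frac{(\vartheta+j)^2}{1+z(\vartheta+j)}\ \big(q^{H/z}I_V\big)\,.$$
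Define $\Pi(a)=G(-L/z,-z)\,q^{-H/z}\,(S_W^{-1}a)|_V$. By \eqref{mirW},
\begin{equation}\label{Pi1}
\Pi(1)=(1-y)\,\mathcal G\,\II(z)\,,\qquad\mathcal G\in1+z\QQ[y,\vartheta][[z]]\,.
\end{equation}
Since $G(L/z,z)=1+\dots$, we obtain
$$\bt|_V=(1-x^0)z+x^0\Big(t-\sum H_i\log q_i\Big)+\dots\,,\qquad x^0=(1-y)\varpi\,.$$

The twisting class on $\overline M_{g,n}(V,\beta)$ is $1+\dots$, and the virtual
dimension is $n$. Hence, on $V$, the form $\omega^\bt_{g,n}$ vanishes if the degrees of
the inputs sum to more than $n$. If they sum to $n$, only the displayed terms of $\bt$
contribute, and the dilaton and divisor equations give
$$\omega^\bt_{g,n}=\omega^x_{g,n}\,,\qquad x=(x^0,x^0t)\,.$$
The same count for 2-point functions shows $q^{-H/z}S_\bt^{-1}=S_t^{-1}+\dots$ on $V$.
Therefore
\begin{equation}\label{Pi2}
\Pi(a)=\mathsf S^{-1}\,(R^{-1}a)|_V\,,\qquad\mathsf S=S_t+\dots\,.
\end{equation}

\subsection{A rational projection}
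We work in this subsection with even classes. The quantum differential equation
states that $\Pi$ intertwines $-z\theta_i$ and $-zy\partial_y$ with
$$\nabla_i=-z\theta_i+(H_i+\theta_i\sigma)\star\,,\qquad
\nabla_y=-zy\partial_y+(D+y\partial_y\sigma)\star\,.$$
Choose monomials in $H_i,D$ which form a basis of $H^\ev(W)$, and apply the
corresponding monomials in $\nabla_i,\nabla_y$ to $1$. In the grading of the quantum
cohomology of $W$, the variable $y$ has degree 0, while $q_i$, $z$, and the equivariant
parameter have positive degrees. So the transition matrix is block triangular, and
the diagonal blocks are series in $y$ with constant term 1. The resulting vectors are
thus a basis over $\CC((y))[q,z]$. By \eqref{Pi1} and Lemma \ref{module}, $\Pi$ takes
values in
\begin{equation}\label{span}
\bigoplus_\alpha\cR_y((z))\,\theta^\alpha\II(z)\,.
\end{equation}

Define operators on $H^\ev(V)$ by
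$$\Psi(H^\alpha)=(-z\theta)^\alpha\mathcal G\,\II(z)=\frac{\Pi(\nabla^\alpha1)}{1-y}\,,
\qquad\Psi_0(H^\alpha)=(-z\theta)^\alpha\II(z)\,.$$
Then $\Psi=\Psi_0+\dots$, and the vectors $\Psi(H^\alpha)$ are a basis of \eqref{span}.
So $M=\Psi^{-1}\Pi$ has entries in $\cR_y((z))$. By \eqref{Pi2}, $\mathsf S\Psi$ is a power
series in $z$ over $\Lambda$ which is 1 modulo the maximal ideal. Its inverse $N$ is then
a power series, and
$$MR=(N,0)\ \text{ on }H^\ev(V)\oplus H^\ev(U)\,,\qquad N=\Psi_0^{-1}S_t^{-1}+\dots\,.$$
We conclude that $M$ has entries in $\cR_y[[z]]$.

Give the target of $M$ the Poincar\'e pairing of $V$. The operator
$MM^\dagger=(MR)(MR)^\dagger$ has lowest term $(\Psi_0^\dagger\Psi_0)^{-1}$. Up to a constant
matrix, this is the inverse of the Gram matrix of $\Omega$ on $\cM$. By \eqref{cap}, its
entries lie in $\cR$. Its determinant is nonzero at $q=0$, and inverting it proves the
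first claim of Proposition \ref{rational}.

Given $P$, complete $e_0,\dots,e_h$ to a Darboux basis of $\cM$ by vectors in $P$. Let
$\Phi$ be the operator of degree 0 which sends the standard Darboux basis of $\HH$ to
this one. Both $\Phi$ and $S_t^{-1}$ carry $H^0$, $H^{\leq2}$, $H^{\leq4}$ to the line of
$e_0$, to $T$, and to $e_0^\perp$. So
$$R_0=\Phi^{-1}S_t^{-1}$$
is a homogeneous $R$-matrix, and $\Phi^{-1}\Psi_0$ has entries in $\cR[z]$. Let
$$M_1=\Phi^{-1}\Psi_0M\,,\qquad M_2=(M_1M_1^\dagger)^{-1/2}M_1\,.$$
Since $M_1M_1^\dagger=1+\dots$, the binomial series converges $z$-adically. The operator
$M_2$ is defined over $\cR_y[[z]]$ and satisfies
$$M_2M_2^\dagger=1\,,\qquad M_2R=(R_V,0)\,,\qquad R_V=R_0+\dots\,.$$

\subsection{Proof of Proposition \ref{rational}}
The operator $\pi=M_2^\dagger M_2$ is a self-adjoint idempotent. Let $\pi_0$ be its value at
$z=0$. The $R$-matrix
$$K=\big(\pi_0\pi+(1-\pi_0)(1-\pi)\big)\big(1-(\pi-\pi_0)^2\big)^{-1/2}$$
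satisfies $K\pi=\pi_0K$. Hence
$$\mathsf U=\big(M_2,\,K(1-\pi)\big)$$
is an $R$-matrix over $\cR_y$ with target $H^\ev(V)\oplus\ker\pi_0$. We extend it by the
identity on odd classes. By Lemma \ref{poly} and Proposition \ref{Rloc}, the system
$$\mathsf U\omega^W=(\mathsf UR)\omega^\bt$$
takes values in $\cR_y$, and $\mathsf UR$ is block diagonal.

Evaluate the right side on $n\geq1$ inputs of degree 1 from $V$. The graphs are connected,
so all vertices lie on $V$. Legs have degree at least 1, even edges have degree at least
2, and odd edges have degree at least 3. By Section \ref{low}, a vertex vanishes if the
degrees of its inputs sum to more than its valence. So only the terms of lowest degree
survive, and the result is
$$(R_0\omega^x)_{g,n}\,,\qquad x^0=(1-y)\varpi\,.$$
After division by $(1-y)^{2-2g-n}$, Lemma \ref{AB} identifies this with $\Phi^*\cC^P_{g,n}$, up
to constants in genus 1. By \eqref{cap}, the values lie in $\cR$. The case $n=0$ follows
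from \eqref{dil}. \qed

\section{Conifold transitions}

\subsection{Degeneration}
We need the following form of the results of Li and Ruan \cite{LR}. The notation is as in
Section \ref{inv}.

\begin{Lemma}\label{LR}
Let $Z_0$ be a polarized nodal 3-fold with trivial canonical bundle.
\begin{enumerate}
\item[(i)] If $V\to Z_0$ is a projective small resolution and $\beta\in H_2(V)$ has positive
degree on $Z_0$, then $N^V_{g,\beta}=\sum_{\gamma\mapsto\beta}N^{Z_0}_{g,\gamma}$.
\item[(ii)] Let $\mathcal Z$ be a polarized deformation of $Z_0$ over a small disk. Suppose that,
at each node, either $\mathcal Z$ is nonsingular or the family is locally trivial. For
$\mathsf b\in H^2(\mathcal Z^\circ,\ZZ/2)$ and $d>0$, the sum
$\sum_{\deg\gamma=d}(-1)^{\mathsf b\cdot\gamma}N_{g,\gamma}$ is the same for all fibers.
\end{enumerate}
\end{Lemma}

\begin{proof}
In (i), degenerate $V$ to the normal cone of the exceptional curves. In (ii), make a base
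change of order 2 and blow up the nodes. The nodes which persist give a relative divisor.
The class $\mathsf b$ extends across it, since $H^1(\PP^1\times\PP^1,\ZZ/2)=0$. So the sign is
locally constant on the moduli space of maps to the family.

In both cases, the special fiber is $\widetilde Z_0$ together with components on which the
polarization is trivial. We apply the degeneration formula \cite{LR,Li}. Since
$K_{\widetilde Z_0}=E$, relative maps to $(\widetilde Z_0,E)$ with contact partition $\mu$ have
virtual dimension $\ell(\mu)-2|\mu|$, which is negative unless $\mu$ is empty. The remaining
connected curves of positive degree lie on $\widetilde Z_0$.
\end{proof}

The classes of degree 0 are governed by \cite{FP}. Let $c_0=1$ and $c_1=\frac1{12}$. A
$(-1,-1)$-curve with parameter $Q$ contributes $c_g\mathrm{Li}_{3-2g}(Q)$ to $F_g$. For $g\geq2$,
constant maps contribute $-\frac12\chi\,c_g\zeta(3-2g)$.

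\subsection{Webs containing a plane}
Write $\CC^8=\CC^3\oplus\CC^5$. A general web which vanishes on $\CC^3$ is
$$\mathsf Q_0(p)(\upsilon+\xi)=\mathsf l(p;\upsilon,\xi)+\mathsf m(p;\xi)\,,$$
with $\mathsf l$ trilinear, and $\mathsf m$ linear in $p$ and quadratic in $\xi$. Let $X_0$ and
$Y_0$ be its base locus and double octic. From now on,
$$V=\{(\xi,p)\ |\ \mathsf l(p;\cdot,\xi)=0,\ \mathsf m(p;\xi)=0\}\subset\PP^4\times\PP^3\,.$$
The equations have bidegrees $(1,1),(1,1),(1,1),(2,1)$, so $V$ is admissible. Let $V'$ be the
proper transform of $X_0$ in the blow-up of $\PP^7$ along $\PP(\CC^3)$. Both $V$ and $V'$ map to
the quintic $Z_5\subset\PP^4$ defined by the determinant of the $4\times4$ matrix
$(\mathsf l,\mathsf m)$. The point $(\xi,p)\in V$ also determines the isotropic 4-plane
\begin{equation}\label{plane}
\Xi=\CC^3\oplus\CC\xi\,.
\end{equation}
We obtain the diagram of \cite{Mi,CR},
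$$X_0\longleftarrow V'\longrightarrow Z_5\longleftarrow V\longrightarrow Y_0\,.$$
Let $H,H_1,H_2$ be the hyperplane classes of $\PP^7,\PP^4,\PP^3$.

\begin{Lemma}\label{geom}
The four maps are small resolutions of nodes.
\begin{enumerate}
\item[(i)] $V'$ is the flop of $V$ in $46$ curves of class $(0,1)$, and $H=4H_1-H_2$.
\item[(ii)] $V'\to X_0$ contracts $10$ curves of $H_1$-degree $1$.
\item[(iii)] $V\to Y_0$ contracts $84$ curves of class $(1,0)$, over the forms of corank $2$, and
$10$ curves of class $(2,0)$, over forms of corank $1$.
\end{enumerate}
In a general deformation $\mathsf Q_0+\epsilon\mathsf Q_1$, the $84$ nodes persist, and the total
spaces are nonsingular at the other nodes of $X_0$ and $Y_0$.
\end{Lemma}

\begin{proof}
All degeneracy loci below are transverse by Bertini's theorem. The $4\times4$ matrix has corank 2
at 46 points, and $V,V'$ are the two determinantal resolutions. The relation in (i) follows from
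the exact sequence on $Z_5^\circ$,
$$0\to\mathcal O(-H-H_1)\to\mathcal O(-H_1)^3\oplus\mathcal O(-2H_1)\to\mathcal O^4
\to\mathcal O(H_2)\to0\,.$$

There are $\binom52=10$ pairs $(p,\upsilon)\in\PP^3\times\PP^2$ with
$\mathsf l(p;\upsilon,\cdot)=0$. The points $\upsilon$ are the singularities of $X_0$. The local
equation there is $\upsilon_1\xi_1+\upsilon_2\xi_2+O(\xi^2)=0$, which gives (ii).

Away from the 10 points $p$, the form $\mathsf Q_0(p)$ is the sum of three hyperbolic planes and a
binary form, the restriction of $\mathsf m$ to $\ker\mathsf l(p)$. The binary form vanishes at the
84 points of corank 2. There $Y_0$ has a node, and the fiber of $V$ is a line. At each of the 10
points, $\mathsf m$ is nondegenerate on the 3-dimensional kernel, so $\mathsf Q_0(p)$ has corank 1.
The restriction of $\mathsf l(\cdot\,;\upsilon,\cdot)$ to this kernel gives local coordinates on
$\PP^3$, in which the leading term of $\det\mathsf Q_0$ is the quadratic form dual to $\mathsf m$. So
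$Y_0$ has a node, and the fiber of $V$ is a conic.

The last claim holds since the locus of corank 2 is met transversely and
$\mathsf Q_1(p)(\upsilon)\neq0$ for the 10 pairs.
\end{proof}

The construction of $\mathsf b$ applies to the family of double octics away from corank 2. The
section \eqref{plane} shows $\mathsf b=H_1$ mod 2 on $Y_0^\circ$. By Lemmas \ref{LR} and \ref{geom},
\begin{equation}\label{sumrule}
N^X_{g,d}=\sum_{H\cdot\beta=d}N^{V'}_{g,\beta}\,,\qquad
N^Y_{g,d}=\sum_m(-1)^mN^V_{g,(m,d)}\,.
\end{equation}
The sums are finite, uniformly in $g$. We will also use $\chi(V)=\chi(V')=-108$ and
\begin{equation}\label{chern}
\int_VH_2^3=2,\quad\int_Vc_2H_2=44,\quad\int_{V'}H^3=16,\quad\int_{V'}c_2H=64\,.
\end{equation}

\section{Boundary expansions}

\subsection{The mirror map}
Let $Q_1=e^{t_1}$ and $Q_2=e^{t_2}$ be the K\"ahler parameters of $V$. Those of $V'$, for the basis
$H_1,H$, are
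$$Q_1'=Q_1Q_2^4\,,\qquad Q_2'=Q_2^{-1}\,.$$
The two coordinate planes glue to a surface. It contains the arc $\mathsf a$ formed by the segments
$$\{Q_2=0,\ Q_1\in[-1,0]\},\quad\{Q_1=0,\ Q_2\in[-\infty,0]\},\quad\{Q_2'=0,\ Q_1'\in[0,1]\}\,.$$
The ends are $o_Y$, where $Q_1=-1$, and $o_X$, where $Q_1'=1$. On the mirror side, let
$$b=\frac1{q_2}\,,\qquad q=-\frac{q_1}{q_2^2}\,.$$

\begin{Lemma}\label{map}
The functions $q_1,q_2,\varpi$ of $V$ extend meromorphically to a neighborhood of $\mathsf a$.
\begin{enumerate}
\item[(i)] At $o_X$, the functions $v=b/q$ and $q$ are local coordinates. The curve $v=0$ is
$Q_1'=1$. On it, $-\varpi/b=I_0(q)$ and $\log Q_2'=t_X(q)$.
\item[(ii)] At $o_Y$, there are local coordinates $u,w$ with $b=u/w$ and $q=w^{-2}$. The curve $u=0$
is $Q_1=-1$. On it,
$$-\varpi/b=-\tfrac12w+O(w^2)\,,\qquad Q_2=\tfrac1{256}w+O(w^2)\,.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
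With $(x)_k=\Gamma(x+k)/\Gamma(x)$, we have
$$\II=\sum_{m,n\geq0}q_1^{m+H_1}q_2^{n+H_2}
\frac{(2H_1+H_2+1)_{2m+n}\,(H_1+H_2+1)_{m+n}^3}{(H_1+1)_m^5\,(H_2+1)_n^4}\,.$$
We write $\equiv$ for equality modulo $H^{\geq4}(V)$, which retains exactly $\varpi$ and $t$. For a
divisor class $\epsilon$, we have $(1+\epsilon)_m\equiv m!\,(1+h_m\epsilon)$.

\smallskip\noindent$\bullet$ {\em Along $q_2=0$.} Let $q_1=\rho/(1+\rho)^2$. The classical series
$\sum\binom{2m}mq_1^m$, weighted by $1$, $h_{2m}-h_m$, and $h_m$, equal $\frac{1+\rho}{1-\rho}$ times $1$,
$\log(1+\rho)$, and $-2\log(1-\rho)$ respectively. Hence
\begin{equation}\label{e1}
\II\equiv\sum_nq_2^{n+H_2}\frac{(2\theta_1+H_2+1)_n(\theta_1+H_2+1)_n^3}{(H_2+1)_n^4}\,f\,,
\end{equation}
$$f=\frac{1+\rho}{1-\rho}\ \rho^{H_1}\left(\frac{1+\rho}{(1-\rho)^8}\right)^{H_2}.$$
At $\rho=-1$, let $u=(1+\rho)/\sqrt{-\rho}$ and $w=q_2u$. Then $q_1=-u^{-2}$, and
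$$f=e^{\pi iH_1}u^{1+H_2}\sum_{j\geq0}f_ju^j\,,\qquad f_0=\tfrac12\cdot256^{-H_2}\,.$$
On $u^{1+H_2+j}$, the operator $2\theta_1+H_2+1$ acts by $-j$. So only $n\leq j$ contributes,
$$\II\equiv e^{\pi iH_1}u\,w^{H_2}\sum_{n\leq j}f_j\,
\frac{(-j)_n\left(\frac{1+H_2-j}2\right)_n^3}{(H_2+1)_n^4}\,w^nu^{j-n}\,.$$
At $u=0$, only $n=j$ remains in the sum. The terms with odd $j$ then contain $H_2^3$ and drop out. The
coefficient of $H_1$ in $\sum f_ju^j$ is $\frac{1+\rho}{u(1-\rho)}\log(-\rho)$, which is odd in $u$. Hence
$t_1=\pi i$ on $u=0$. The other formulas of (ii) are read from $f_0$.

\smallskip\noindent$\bullet$ {\em Along $q_1=0$.} In the same way,
\begin{equation}\label{e2}
\II\equiv\sum_mq_1^{m+H_1}\frac{(\theta_2+2H_1+1)_{2m}(\theta_2+H_1+1)_m^3}{(H_1+1)_m^5}\
\frac{q_2^{H_2}}{(1-q_2)^{1+5H_1}}\,.
\end{equation}
Expand the last factor in the powers $b^{1+5H_1-H_2+j}$. The two products of operators act by
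$(-E-j)_{2m}$ and $(-H-j)_m^3$, where $E=H-H_1$. The second vanishes unless $d=j-m\geq0$. With
$a=-q_1/q_2$, we obtain
$$\II\equiv-b\,a^{H_1}\sum_{d\geq0}b^{d+H}\varphi_d\,,\qquad
\varphi_d=\sum_{m\geq0}\frac{(H+H_1+1)_{m+d}^4\ a^m}{(H_1+1)_m^5(H+1)_d^3(E+1)_{d-m}}\,.$$
The double series converges near $a=b=0$.

\smallskip\noindent$\bullet$ {\em Along $b=0$, with $a$ finite.} By the binomial theorem,
\begin{multline}\label{e3}
\varphi_d\equiv\frac{(a\partial_a+H+H_1+1)_d^4\,(1+a)^{E+d}}{(H+1)_d^3\,(E+1)_d}\\
+(4H-H_1)\sum_{m\leq d}\frac{(m+d)!^4\,h_m\,a^m}{m!^5\,d!^3\,(d-m)!}\,.
\end{multline}
We have $q=ab$ and $v=1/a$. The function $a^{-E-d}\varphi_d$ is holomorphic at $v=0$. Since
$3H+E=4H-H_1$, its value there is
$$\binom{2d}d^4\big(1+8(h_{2d}-h_d)H\big)\,.$$
Therefore $-\II/b\equiv I_0(q)+I_1(q)H$ on $v=0$, which gives the formulas of (i).

\smallskip
In \eqref{e1}, \eqref{e2}, and \eqref{e3}, the $k$-th term is obtained from a fixed function by $4k$ or
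$5k$ first order operators with constants of size $O(k)$, and division by $k!^4$ or $k!^5$, up to factors
of exponential growth. The polynomial in \eqref{e3} also grows exponentially. By Cauchy's estimates, the
series converge near the segments $q_1\leq0$, $q_2\leq0$, and $a\geq0$. By the maximum principle, they also
converge at the ends, in the coordinates $(u,w)$ and $(v,q)$.

To first order in the normal coordinate, the mirror map along the three segments is
\begin{gather*}
(Q_1,Q_2)=\Big(\rho,\ \frac{q_2(1+\rho)}{(1-\rho)^8}\Big),\qquad
(Q_1,Q_2)=\Big(\frac{q_1}{(1-q_2)^5},\ q_2\Big),\\
(Q_1',Q_2')=\Big(\frac a{1+a},\ b(1+a)\Big).
\end{gather*}
It maps the union of the segments bijectively to $\mathsf a$, with nonzero Jacobian in the four charts. So
it is invertible near $\mathsf a$.
\end{proof}

\subsection{The potentials at the two ends}
At $o_X$ and $o_Y$, we use linear coordinates $x^0,x,s$ on $\HH/P_V$ defined by
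\begin{align*}
o_X:&\quad x=x^0\log Q_2'\,,\quad s=x^0\log Q_1'\,,\\
o_Y:&\quad x=x^0\log Q_2\,,\quad s=x^0\log Q_1^2\,,
\end{align*}
with branches for which $s$ vanishes at the end. Define $\cF^X_g$ and $\cF^Y_g$ by \eqref{hom}, with
$\chi=-128$ in both cases. Let
$$\mathcal S_0=-5s^2\log s\,,\quad\mathcal S_1=-\tfrac56\log s\,,\quad
\mathcal S_g=10\,c_g\,(2g-3)!\,s^{2-2g}\ \ (g\geq2)\,.$$

\begin{Prop}\label{ends}
The potentials $\cF_g$ of $V$ continue analytically along $\mathsf a$. Near $o_Z$, for $Z=X,Y$, the difference
$\cF_g-\mathcal S_g(s)$ is holomorphic across $s=0$. Its restriction to $s=0$ is $\cF^Z_g(x^0,x)$, up to a
quadratic form in genus $0$ and a constant in genus $1$.
\end{Prop}

\begin{proof}
The vectors $e^{-t}\theta^\alpha\II$, taken modulo $H^{\geq4}(V)$, are polynomials in $\varpi$, $\theta_it_j$, and
their derivatives. They determine the position of $P_V$ in $\cM$ and of the vectors $\partial/\partial t_j$ in
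$T$. By Proposition \ref{rational} and Lemma \ref{map}, the series $\partial^3F_0$, $\partial F_1$, and $F_g$ for
$g\geq2$ are therefore meromorphic near $\mathsf a$.

A meromorphic germ which is a formal power series is holomorphic. We apply this along each segment, starting
from $Q_1=Q_2=0$. By Lemma \ref{LR}(i), the coefficient of every positive power of the normal coordinate is a
polynomial on the segment. The coefficient of the zeroth power is the rational function given by the classical
terms and the contracted curves. Hence, after subtraction of this rational function, the series converge near
the segment. At $Q_2=\infty$, the series of $V$ become those of $V'$ by the flop formula of \cite{LR}, so the
argument continues along the third segment.

At both ends, exactly 10 contracted curves have parameter $e^\mu$ with $\mu=s/x^0$. The functions
$\mathrm{Li}_3(e^\mu)+\frac12\mu^2\log\mu$ and $\mathrm{Li}_1(e^\mu)+\log\mu$ are holomorphic at $\mu=0$, and
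$$\mathrm{Li}_{3-2g}(e^\mu)=(2g-3)!\,\mu^{2-2g}+\zeta(3-2g)+O(\mu)\,,\qquad g\geq2\,.$$
So the singular part is $\mathcal S_g(s)$. The 10 curves leave behind $\frac{10}{12}\log x^0$ in genus 1 and
$10c_g\zeta(3-2g)$ for $g\geq2$. Both terms change $\chi$ from $-108$ to $-128$. At $o_Y$, the 84 lines contribute
$84c_g\mathrm{Li}_{3-2g}(-1)$. The remaining terms are matched by \eqref{sumrule} and \eqref{chern}.
\end{proof}

\section{Holomorphic anomaly for the double octic}

\subsection{Restriction to the boundary curve}
The functions $\cF^Y_g$ define a cone, a polarization $P_Y$, and an amplitude as in Section \ref{cy}. Let $\II_X$ be
the $I$-function of the admissible 3-fold $X$.

\begin{Prop}\label{descent}
There are a path from $q=0$ to $q=\infty$ and a linear symplectic identification under which $\II_X(q)$ continues to
the point $\pm(\varpi_Y,\varpi_Yt_Y)$ of the cone of $Y$, and the amplitude of $X$ continues to the amplitude of $Y$.
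\end{Prop}

\begin{proof}
By Proposition \ref{rational}, the module $\cM$, its symplectic form, and the amplitude of $V$ are single valued on
$\{q_1q_2\delta\neq0\}$. Two branches of $\II$ differ by a constant symplectic map, which therefore respects the
amplitude. We evaluate the amplitude at the point
$$\II'=-\II/b$$
of the cone.

Take $(b,q)$ as coordinates. By Lemma \ref{map}, the curves $s=0$ at $o_X$ and $o_Y$ are the two ends of the curve
$\{b=0,\ q\in\CC^*\}$. Join them by a simple path in this curve which avoids $q=\frac1{256}$ and the closure of
$\{\delta=0\}$. Let $\mathcal N$ be the product of a thin disk around the path with a small $b$-disk, and let
$\mathcal N^*$ be the locus $b\neq0$. We will use the following consequence of the Laurent expansion in $b$:
\begin{enumerate}
\item[$(*)$] a holomorphic function on $\mathcal N^*$ which extends across one point of $b=0$ extends to $\mathcal N$.
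\end{enumerate}

Continue $\II'$ over $\mathcal N^*$ from $o_X$. Proposition \ref{ends} provides Darboux coordinates
$(x^0,x,s;p_0,p,p_s)$ on $\HH$ and a polarization $P$ from the end $o_X$. After comparing branches, it provides a second
set, marked by a check, from the end $o_Y$. We absorb the quadratic forms of Proposition \ref{ends} in the momenta.

Let $\mathsf v=\partial/\partial p_s$, so $s=\Omega(\mathsf v,\cdot)$. By the form of $\mathcal S_0$, the monodromy of $\II'$
around $b=0$ is
$$1-20\pi i\ \mathsf v\otimes s\,.$$
The same formula holds in the checked coordinates. Hence $\check s=\pm s$ and $\check{\mathsf v}=\pm\mathsf v$. In particular,
$$\mathsf v\in P\cap\check P\,.$$

All coordinates of $\II'$ except $p_s$ are single valued, and extend to $\mathcal N$ by $(*)$. On $b=0$, we have $s=0$, and
we obtain a curve in the symplectic space
$$\overline\HH=\mathsf v^\perp/\CC\mathsf v\,.$$
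By Lemma \ref{map}(i) and Proposition \ref{ends}, the curve is the continuation of $\II_X(q)$. At the far end, it lies on the
cone of $Y$. The coordinates $\check x^0$ and $\check x$ are linear on $\overline\HH$, so they solve \eqref{PF}. A solution at
$q=\infty$ is determined by its leading term, which is $w$ times a polynomial in $\log w$. Lemma \ref{map}(ii) then gives
$\check x^0=\pm\varpi_Y$ and $\check x/\check x^0=t_Y$.

We turn to the amplitudes. The determinant formed by $(x^0,x,s)$ and its derivatives in $b$ and $q$ is holomorphic on
$\mathcal N$ and nonzero at the start of the path. After perturbing the path and shrinking $\mathcal N$, it has no zeros. Then
$P$ is a polarization at all points of $\mathcal N^*$.

Let $T'=T\cap\ker s$, with coordinates $x^0,x$. Let $\overline\cC{}^P$ be the restriction of $\cC^P$ to $T'$, with
$\mathcal S_g(s)$ subtracted when $n=0$. Near the start of the path, its components are derivatives of $\cF_g-\mathcal S_g$ in
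$x^0$ and $x$. They are invariant under the loop around $b=0$, which generates $\pi_1(\mathcal N^*)$. By $(*)$, they extend to
$\mathcal N$. Their restrictions to $b=0$ are the continuations of $d^n\cF^X_g$. Near the far end, define
$\overline\cC{}^{\check P}$ in the same way. It restricts to $d^n\cF^Y_g$.

Since $\mathsf v\in P\cap\check P$, formula \eqref{prop} shows that $\Delta=\Delta_{P,\check P}$ lies in $\mathrm{Sym}^2T'$. The space
$T'$ embeds in $\overline\HH$ as a Lagrangian, and $\Delta$ is the propagator between $P/\CC\mathsf v$ and
$\check P/\CC\mathsf v$. A vertex of valence 0 occurs only in the graph without edges, and
$\mathcal S_g(s)=\mathcal S_g(\check s)$ for $g\geq2$. The relation $\cC^{\check P}=\Delta*\cC^P$ therefore restricts to
$$\overline\cC{}^{\check P}=\Delta*\overline\cC{}^P\,.$$
As $b\to0$, the image of $T'$ tends to the tangent space of the cone in $\overline\HH$. The limit of the last equation is the
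assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{pf1}
Let $\Omega_{ij}=\Omega(\DD^i\II_X,\DD^j\II_X)$. We have $\Omega_{01}=\Omega_{02}=0$ and $\Omega_{03}(0)=16$. Differentiating and
using \eqref{PF}, we find
$$\Omega_{03}=\Yu\,,\quad\Omega_{12}=-\Yu\,,\quad\Omega_{13}=-\kappa\Yu\,,\quad\Omega_{23}=\tfrac12\kappa\Yu\,.$$
So Proposition \ref{rational} holds for $X$ over $\cR=\CC[q][(1-256q)^{-1}]$. The vectors $e_0=\II_X$, $e_1=\DD\II_X$, and
$$f^1=\frac1\Yu\,\DD^2\II_X\,,\qquad f^0=-\frac1\Yu\Big(\DD^3-\kappa\DD^2-\frac\kappa2\DD\Big)\II_X$$
form a Darboux basis with $\Omega(f^I,e_J)=\delta_{IJ}$. Let $P_0$ be the span of $f^0,f^1$, and let
$$\mathcal V_{g,n}=\Yu^{g-1}\cC^{P_0}_{g,n}\,.$$
The components of $\mathcal V$ in the basis $e_0,e_1$ lie in $\cR$. By Proposition \ref{descent}, the same rational functions
describe the amplitude of $Y$.

For $Z=X,Y$, the polarization $P_Z$ consists of the differential operators, applied to $\II_X$, which annihilate $\varpi_Z$ and
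$\varpi_Zt_Z$. Write $\Delta_{P_0,P_Z}=\sum\Delta^{IJ}e_I\otimes e_J$. By \eqref{prop}, the operators
$$\DD^2+\Yu\Delta^{11}\DD+\Yu\Delta^{01}\,,\qquad
\DD^3-\kappa\DD^2-\Big(\frac\kappa2+\Yu\Delta^{01}\Big)\DD-\Yu\Delta^{00}$$
annihilate both functions. Solving for the coefficients gives
$$\Yu\,\Delta_{P_0,P_Z}=\mathbf A=A_1\,e_1\otimes e_1+A_2\,(e_0\otimes e_1+e_1\otimes e_0)+A_3\,e_0\otimes e_0\,.$$
Therefore, for both choices of $Z$,
\begin{equation}\label{final}
\Yu^{g-1}\,d^n\cF^Z_g=(\mathbf A*\mathcal V)_{g,n}\,.
\end{equation}
The left side is computed by \eqref{dil} and by
\begin{equation}\label{eps}
d^n\cF^Z_g(\varepsilon,\dots,\varepsilon)=\varpi^{2-2g}(\DD t)^n\,\partial_t^nF^Z_g\,,\qquad\varepsilon=e_1-Be_0\,.
\end{equation}

For $Z=Y$, the functions $\Yu/\varpi^2$, $\DD t$, $B$, and $A_i$ are bounded at $q=\infty$. So is the left side of \eqref{final}.
Applying $(-\mathbf A)*$, we see that the components of $\mathcal V$ are bounded at $q=\infty$. They therefore lie in $\CC[\kappa]$.
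Define
$$\mathsf P_1=(\mathbf A*\mathcal V)_{1,1}(e_1)\,,\qquad\mathsf P_g=(\mathbf A*\mathcal V)_{g,0}\quad(g\geq2)\,.$$
Parts (ii) and (iii) follow from \eqref{final}, since $1+\frac{128}{24}=\frac{19}3$. Part (i) is the equation $\Omega_{03}=\Yu$,
written in the coordinates of $Z$.

For fixed $q$, the $A_i$ are affine coordinates of $P_Z$ on the Lagrangian Grassmannian. The monodromy group of \eqref{PF} is
Zariski dense in $\mathrm{Sp}_4$ by \cite{BH}, so the branches of $P_Z$ are Zariski dense in the Grassmannian. Hence
$\kappa,A_1,A_2,A_3$ are algebraically independent for either $Z$, which proves uniqueness. \qed

\subsection{Proof of Theorem \ref{HAE}}
The left side of the equation is the derivative of $(\mathbf A*\mathcal V)_{g,0}$ with respect to $\mathbf A$ in the direction
$\varepsilon\otimes\varepsilon$. Differentiation cuts one edge and places $\varepsilon$ on the two new legs. The cut graph has one
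or two components. By \eqref{final}, the derivative is
$$\frac{\Yu^{g-2}}2\Big(d^2\cF^Z_{g-1}(\varepsilon,\varepsilon)+
\sum_{i=1}^{g-1}d\cF^Z_i(\varepsilon)\,d\cF^Z_{g-i}(\varepsilon)\Big)\,.$$
Substituting \eqref{eps} completes the proof. \qed

\subsection{Proof of Corollary \ref{GV}}
The Gopakumar-Vafa invariants $n^V_{g,\beta}$ of the nonsingular 3-fold $V$ are integers \cite{IP}, and they vanish for fixed
$\beta$ and large $g$ \cite{DIW}. For $d>0$, only finitely many classes $(m,d)$ occur, by Lemma \ref{LR}(i). Let
$$n^+_{g,d}=\sum_{m\text{ even}}n^V_{g,(m,d)}\,,\qquad n^-_{g,d}=\sum_{m\text{ odd}}n^V_{g,(m,d)}\,.$$
Set $Q_1=-1$ in the terms with $d>0$ of the Gopakumar-Vafa formula for $V$. By \eqref{sumrule}, we obtain the first claim. The second
follows by setting $Q_1=1$ and applying Lemma \ref{LR}, with $\mathsf b=0$, to a smoothing of all 94 nodes of $Y_0$. \qed

\end{document}
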